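\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{Tot.Var.}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[1]{\smallskip\noindent\texttt{#1}}

\title[SBV regularity for $L^\infty$ entropy solutions of 1D systems]{SBV Regularity for $L^\infty$ Entropy Solutions of Genuinely Nonlinear Systems with Riemann Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
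\keywords{Conservation laws; SBV regularity; Glimm--Lax decay; relative entropy; front tracking.}

\begin{document}

\begin{abstract}
We prove that every entropy solution with small oscillation of a strictly hyperbolic, genuinely nonlinear system
\[
u_t+f(u)_x=0
\]
has locally bounded variation, obeys the Glimm--Lax decay estimate, and is $\SBV$ in space outside a countable set of times. The result covers all such $2\times2$ systems, and the $N\times N$ ones having a coordinate system of Riemann invariants. The initial datum may have infinite variation, and the solution is not assumed to have traces or to come from an approximation scheme.

The proof combines a fractional regularity estimate with a weighted relative entropy estimate. The latter compares $u$ with a front-tracking function whose fronts are steered by $u$ itself. Iterating the comparison from small to large scales, we find that $u(t)$ is at distance zero from a bounded set of $\BV$.
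\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the regularity of bounded solutions of the system
\begin{equation}\label{E:cl}
u_t+f(u)_x=0,\qquad u:(0,T)\times\R\to\Omega\subset\R^N,\qquad f\in C^\infty .
\end{equation}
The system is strictly hyperbolic, all its fields are genuinely nonlinear, and $\Omega$ is a sufficiently small ball around a state $u^*$. An \emph{entropy solution} is a measurable distributional solution such that
\begin{equation}\label{E:ent}
\eta(u)_t+q(u)_x\le0
\end{equation}
for every entropy pair $(\eta,q)$ of class $C^2(\overline\Omega)$ with $\eta$ convex.

For a single equation the regularizing effect has two stages. Oleinik's inequality puts every bounded entropy solution in $\BV_\loc$ at positive times. Ambrosio and De Lellis \cite{ADL} then showed that $u_x(t)$ has no Cantor part, except at countably many times. Nothing but boundedness is asked of the initial datum.

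For systems, Bianchini and Caravenna \cite{BC} proved the $\SBV$ property for the semigroup solutions whose initial datum has small total variation. Bianchini and Yu \cite{BY} treated general fluxes, and Ancona, Caravenna and Marson \cite{ACM} treated balance laws. These theorems start from a solution already known to have small variation. They do not contain the first stage, from $L^\infty$ to $\BV$.

When $N=2$ and the datum is small in $L^\infty$, Glimm and Lax \cite{GL} constructed a solution whose variation per unit length decays like $1/t$; see also \cite{BCM}. Their estimate is proved on the approximations, and it has remained open whether it holds for every entropy solution with small oscillation. The uniqueness theorems of \cite{BMV,ChFK} assume it, or replace it by a priori regularity of order larger than $1/2$. The regularity of general entropy solutions is the subject of conjectures in \cite{ABBCN}. For general genuinely nonlinear $2\times2$ systems it is known, without smallness, that they have vanishing mean oscillation outside a set of dimension one \cite{AMT}, are strongly continuous in time \cite{T1}, and have strong traces \cite{T2}.

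We obtain the missing stage from two estimates. The first one says that, on average in $h$,
\begin{equation}\label{E:rough1}
\iint|u(t,x+h)-u(t,x)|^8\,dx\,dt\lesssim h .
\end{equation}
The second one concerns the squared $L^2$ distance $X_r(t)$ from $u(t)$ to the functions whose variation on intervals of length $2r$ is at most a fixed constant. It says roughly that
\begin{equation}\label{E:rough2}
X_r(t)\le4\,X_{r/512}(t-r).
\end{equation}
What matters is that, for small oscillation, the ratio of the scales can be large while the constant stays equal to $4$. By \eqref{E:rough1}, $X_r\lesssim r^{1/4}$ on average in time. Since $512^{1/4}>4$, iterating \eqref{E:rough2} gives $X_r=0$. This leads to our main result (Corollaries \ref{C:BV} and \ref{C:SBV}).

\begin{theorem}\label{T:main}
Let \eqref{E:cl} be strictly hyperbolic and genuinely nonlinear. If $N\ge3$, assume also that it has a coordinate system of Riemann invariants. There are $\eps_0,C>0$ such that every entropy solution with $\|u-u^*\|_{L^\infty}\le\eps\le\eps_0$ has the following properties, after modification on a null set.
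\begin{enumerate}
\item For all $0<t<T$ and $a<b$,
\begin{equation}\label{E:GL}
\TV\big(u(t);(a,b)\big)\le C\Big(\frac{b-a}{t}+\eps\Big).
\end{equation}
\item $u(t)\in\SBV_\loc(\R)$ for all but countably many $t$, and $u\in\SBV_\loc((0,T)\times\R)$.
\item The absolutely continuous part $\nabla u$ of $Du$ is locally in weak $L^2$, hence in $L^p_\loc$ for all $p<2$.
\end{enumerate}
Properties (2) and (3) hold as well for solutions defined on any open subset of $\R^2$.
\end{theorem}

For these systems, then, the small variation required in \cite{BC} is replaced by small oscillation, and the semigroup solution by an arbitrary entropy solution. Two limitations should be stated. Smallness in $L^\infty$ is assumed of the solution, and not only of its initial datum. For $N\ge3$ the Riemann invariants are a real restriction, absent from \cite{BC}. Without them we add to that paper only property (3), which is a short consequence of its estimates (Proposition \ref{P:weakL2}). The theorem of \cite{BC} is used in our last step, once $u$ is known to be locally a semigroup trajectory.

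Several tools come from earlier work. Relative entropy with shifts and weights was developed in \cite{LV,KaV,GKV} and combined with front tracking by Chen, Krupa and Vasseur \cite{CKV}. The control of the shifts by the dissipation is used in \cite{CFK}, and weights across rarefactions in \cite{ChFK}. For one equation, Krupa and Vasseur \cite{KrV} transferred Oleinik's inequality from shifted comparison functions to the solution. An algebraic rate is played against a slowly growing stability constant in \cite{BMV,ChFK}, to prove uniqueness. Estimate \eqref{E:rough1} rests on Varadhan's interaction identity, used as in \cite{GP}, and on entropies supported on one side of a level set of a Riemann invariant, as in \cite{Serre,PT,AMT}. The new ingredients are weights that stay close to $1$ even when the variation is large, a decay estimate for the shifted fronts of a system, and the iteration \eqref{E:rough2}.

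\subsection{Structure of the paper}
Section \ref{S:prel} fixes the notation, recalls the results we quote, and builds the entropies and coordinates used later. In Section \ref{S:arg} we state the two estimates (Theorems \ref{T:frac} and \ref{T:step}) and deduce Theorem \ref{T:main} from them.

Section \ref{S:frac} proves the first estimate and derives from it the existence of traces and generalized characteristics. Section \ref{S:ft} constructs the front-tracking functions. Section \ref{S:est} proves the second estimate, by bounding their distance from $u$ (Lemma \ref{L:balance}) and their positive waves (Lemma \ref{L:decay}).

\section{General preliminary notions}\label{S:prel}

Our assumptions on the smooth flux $f$ near $u^*$ are the following.
\begin{enumerate}
\item[(H1)] $Df$ has real eigenvalues $\lambda_1<\dots<\lambda_N$, with right eigenvectors $r_1,\dots,r_N$.
\item[(H2)] $D\lambda_i\,r_i\ne0$ for all $i$.
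\item[(H3)] There are smooth coordinates $w=(w_1,\dots,w_N)$ with $Dw_i\,Df=\lambda_iDw_i$.
\end{enumerate}
For $N\le2$, (H3) follows from (H1). By affine changes of $u$ and of each $w_i$, and a rescaling of time, we arrange that
\begin{gather*}
u^*=0,\qquad f(0)=0,\qquad Df(0)=\mathrm{diag}(\bar\lambda_1,\dots,\bar\lambda_N),\qquad|\bar\lambda_i|\le\tfrac12,\\
w=u+\OO(|u|^2),\qquad\partial_i\lambda_i(0)=1,\qquad r_i=\partial u/\partial w_i .
\end{gather*}
The constants $C,c>0$, and those implied by $\OO$, depend only on $f$ and $\Omega$. The number $\eps_0$ is chosen last, and always $|u|\le\eps\le\eps_0$. We write $s_\pm=\max(\pm s,0)$. Variations are essential variations, and $e_i$ is the $i$-th coordinate vector.

Differentiating the identity in (H3) at $0$ gives
\[
\partial_j\partial_kf_i=(\bar\lambda_i-\bar\lambda_k)\partial_j\partial_kw_i+\delta_{ik}\partial_j\lambda_i .
\]
By symmetry in $j,k$, this vanishes when $i,j,k$ are distinct. Hence there are constants $c_{ij}$ and linear forms $\ell_i(u)=\sum_{j\ne i}\ell_{ij}u_j$ such that
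\begin{equation}\label{E:taylor}
\begin{aligned}
f_i(u)&=\bar\lambda_iu_i+\tfrac12u_i^2+u_i\ell_i(u)+\tfrac12\sum_{j\ne i}c_{ij}u_j^2+\OO(|u|^3),\\
\lambda_i(u)&=\bar\lambda_i+u_i+\ell_i(u)+\OO(|u|^2).
\end{aligned}
\end{equation}

We use Lax's local theory of the Riemann problem \cite[Ch.~5]{Bressan}, \cite[Ch.~8--9]{Daf}. The states joined to $v$ by a small Rankine--Hugoniot jump with speed near $\bar\lambda_i$ form a smooth curve $S_i(\sigma,v)$. We parametrize it by the jump $\sigma$ of $w_i$, and call $s_i(\sigma,v)$ the speed. Then
\begin{equation}\label{E:hug}
\begin{aligned}
w(S_i(\sigma,v))&=w(v)+\sigma e_i+\sigma^3R_i(\sigma,v),\\
s_i(\sigma,v)&=\lambda_i(v)+\tfrac12\sigma+\OO(\sigma^2+|\sigma||v|),
\end{aligned}
\end{equation}
with $R_i$ smooth. The Lax curve $\Psi_i$ is given by
\[
w(\Psi_i(\sigma,v))=w(v)+\sigma e_i+P_i(\sigma,v),\qquad P_i(\sigma,v)=-\sigma_-^3R_i(\sigma,v).
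\]
A small Riemann problem is solved by $N$ waves along these curves, and their strengths are Lipschitz functions of the data.

The next two theorems need only (H1) and (H2).

\begin{theorem}[{\cite[Theorem 2.9 and Ch.~8--9]{Bressan}, \cite[\S13]{BB}}]\label{T:semi}
There is a Lipschitz semigroup $\mathcal S_t$ of solutions of \eqref{E:cl}, defined on a domain $\mathcal D\subset L^1$ containing all integrable functions of sufficiently small variation. On step functions it is given, for short times, by the Lax solutions of the Riemann problems. If $v:[0,1]\to\mathcal D$ is Lipschitz in $L^1$ and $I_t=(-2+t,2-t)$, then
\begin{equation}\label{E:error}
\|v(\tau)-\mathcal S_\tau v(0)\|_{L^1(I_\tau)}\le C\int_0^\tau\liminf_{h\downarrow0}\frac{\|v(t+h)-\mathcal S_hv(t)\|_{L^1(I_{t+h})}}{h}\,dt .
\end{equation}
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1 and Corollaries 3.2, 3.3]{BC}}]\label{T:BC}
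Let $u(t)=\mathcal S_t\bar u$, where $\bar u$ has small variation. Then $u(t)\in\SBV(\R)$ for all but countably many $t$, and $u\in\SBV_\loc(\R^+\times\R)$. Moreover there is a finite measure $\mathfrak m\ge0$ on $\R^+$ such that, for $0<\tau<t$ and all Borel sets $B$,
\begin{equation}\label{E:BC}
\int_B|\nabla_xu(t,x)|\,dx\le C\Big\{\frac{\Ll^1(B)}{\tau}+\mathfrak m([t-\tau,t+\tau])\Big\}.
\end{equation}
\end{theorem}

Here $\mathfrak m$ is the time marginal of the sum of the measures $\mu_i^{ICJ}$ of \cite{BC}.

\subsection{Entropies}
In Riemann coordinates an entropy pair satisfies $q_{w_j}=\lambda_j\eta_{w_j}$. Eliminating $q$ gives
\begin{equation}\label{E:goursat}
(\lambda_j-\lambda_k)\eta_{w_jw_k}+(\lambda_j)_{w_k}\eta_{w_j}-(\lambda_k)_{w_j}\eta_{w_k}=0,\qquad j\ne k.
\end{equation}
Under (H1) and (H3) the Goursat problem for \eqref{E:goursat} is well posed in a coordinate cube \cite[\S9.3 and Ch.~12]{Serre}. This means that smooth data on the $N$ coordinate lines through a point, agreeing at that point, determine exactly one smooth entropy. It is found by solving a linear Volterra system, so it depends smoothly on parameters, including the point.

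Let $\eta_j$ be the entropy equal to $w_j^2/2$ on the $j$-th axis and to $0$ on the other axes. Let $q_j$ be its flux, with $q_j(0)=0$. By \eqref{E:goursat},
\[
\eta_j(u)=\tfrac12u_j^2+\OO(|u|^3).
\]
We take $\Omega$ so small that $\eta^a=\sum_ja_j\eta_j$ is uniformly convex on $\overline\Omega$ for all $a\in[\frac12,2]^N$. Lax's formula for the entropy production at a weak jump from $v$ to $S_i(\sigma,v)$ \cite[\S8.5]{Daf} reads
\begin{equation}\label{E:prod}
\Pi_j(\sigma,v):=[q_j]-s_i(\sigma,v)[\eta_j]=\frac{\sigma^3}{12}\big(\delta_{ij}+\OO(|v|+|\sigma|)\big).
\end{equation}

For an entropy solution set $\mu_\eta=\eta(u)_t+q(u)_x$, and let $\mu=-\mu_{\eta_0}\ge0$ with $\eta_0=\sum_j\eta_j$. For any $C^2$ entropy $\eta$ the entropies $C\|D^2\eta\|_\infty\eta_0\pm\eta$ are convex. Thus $\mu_\eta$ is a measure, and
\begin{equation}\label{E:dom}
|\mu_\eta|\le C\|D^2\eta\|_\infty\,\mu .
\end{equation}

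\begin{lemma}\label{L:chi}
For each $i$ and each small $\zeta$ there are entropy pairs $(\chi^\pm_{i,\zeta},\psi^\pm_{i,\zeta})$, uniformly bounded in $C^2(\overline\Omega)$, which for $(\zeta,u)$ near $0$ have the form
\[
\chi^\pm_{i,\zeta}=(w_i-\zeta)^3_\pm\,g_i(\zeta,u),\qquad\psi^\pm_{i,\zeta}=\Lambda_i(\zeta,u)\,\chi^\pm_{i,\zeta}.
\]
The functions $g_i,\Lambda_i$ are smooth and $g_i(0,0)=1$. The number $\Lambda_i(\zeta,u)$ is an average, with positive weight, of $\lambda_i$ over the $w_i$-segment joining $u$ to $\{w_i=\zeta\}$, and
\begin{equation}\label{E:Lambda}
\Lambda_i(\zeta,u)=\bar\lambda_i+\tfrac34w_i+\tfrac14\zeta+\ell_i(u)+\OO(|u|^2+\zeta^2).
\end{equation}
\end{lemma}

\begin{proof}
Solve \eqref{E:goursat} with data $(w_i-\zeta)^3$ on the $i$-th line through $\zeta e_i$ and $0$ on the other lines. On the hyperplane $\{w_i=\zeta\}$ the solution $\eta$ satisfies the equations with $j,k\ne i$ and zero data, so it vanishes there. The equations with $j=i$ then become homogeneous linear ODEs for $\eta_{w_i}$ along the hyperplane, so $\eta_{w_i}=0$ there. Differentiating them in $w_i$ gives the same for $\eta_{w_iw_i}$. Hence $\eta=(w_i-\zeta)^3g_i$ with $g_i$ smooth.

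The flux is constant on the hyperplane, so we may take $q=\int_\zeta^{w_i}\lambda_i\eta_{w_i}$. Then $\Lambda_i=q/\eta$ is smooth. It is the average of $\lambda_i$ with weight $\eta_{w_i}=3(w_i-\zeta)^2(1+\OO(|u|+|\zeta|))$, and \eqref{E:Lambda} follows from \eqref{E:taylor}. Finally set $(\chi^\pm,\psi^\pm)=\pm(\eta,q)\mathbf 1_{\{\pm(w_i-\zeta)>0\}}$.
\end{proof}

\subsection{A Lagrangian coordinate for each family}
The term $\ell_i$ can be removed by a change of coordinates of Euler--Lagrange type (compare \cite{Wagner}). Set
\[
\rho_i(u)=1+\sum_{j\ne i}\frac{\ell_{ij}u_j}{\bar\lambda_j-\bar\lambda_i},\qquad m_i(u)=\sum_{j\ne i}\frac{\ell_{ij}f_j(u)}{\bar\lambda_j-\bar\lambda_i}.
\]
If $u$ is a solution in a rectangle, there is a Lipschitz function $y_i$ with
\[
\partial_xy_i=\rho_i(u)\in[\tfrac12,2],\qquad\partial_ty_i=-m_i(u).
\]
The function $y_i-x$ has Lipschitz constant $\OO(\eps)$. In the coordinates $(t,y_i)$ a field $(\eta,q)$ becomes $(\eta/\rho_i,\,q-m_i\eta/\rho_i)$, and its divergence is pushed forward as a measure. A speed $s$ becomes $\rho_is-m_i$. By \eqref{E:taylor} and \eqref{E:Lambda},
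\begin{equation}\label{E:tilde}
\begin{aligned}
\tilde\lambda_i&:=\rho_i\lambda_i-m_i=\bar\lambda_i+w_i+\OO(|u|^2),\\
\tilde\Lambda_i&:=\rho_i\Lambda_i-m_i=\bar\lambda_i+\tfrac34w_i+\tfrac14\zeta+\OO(|u|^2+\zeta^2).
\end{aligned}
\end{equation}
The remainders are smooth, so their Lipschitz constant is $\OO(\eps)$ where $|u|+|\zeta|=\OO(\eps)$.

\section{Main $\SBV$ regularity argument}\label{S:arg}

We state here the two estimates behind Theorem \ref{T:main}. Their proofs are in Sections \ref{S:frac} and \ref{S:est}.

\begin{theorem}\label{T:frac}
Let $u$ be an entropy solution in an open rectangle $R$, with $|u|\le\eps\le\eps_0$. For $\varphi\in C^1_c(R;[0,1])$ set
\[
F_\varphi(\delta)=\frac1{\delta^2}\iiint_{|x-x'|<\delta}\varphi(t,x)\varphi(t,x')\,|u(t,x)-u(t,x')|^8\,dx\,dx'\,dt .
\]
Then
\begin{equation}\label{E:frac}
\sup_{\delta>0}F_\varphi(\delta)\le C\|\nabla\varphi\|_{L^1},\qquad\limsup_{\delta\downarrow0}F_\varphi(\delta)\le C\int\varphi\,d\mu .
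\end{equation}
\end{theorem}

For a solution in a rectangle, call a time \emph{regular} if it is a Lebesgue point of $t\mapsto u(t)\in L^1$. Almost every time is regular. Fix once and for all
\[
M=2^{15}N .
\]

\begin{theorem}\label{T:step}
Let $u$ be an entropy solution in an open rectangle containing $[0,1]\times[-3,3]$, with $|u|\le\eps\le\eps_0$. Assume that $0$ and $1$ are regular times.
\begin{enumerate}
\item[(a)] Let $\bar v$ be a function on $(-2,2)$ with $|\bar v|\le\eps$ and $\TV(\bar v)\le M$. Then there is a function $\hat v$ on $(-1,1)$ with $|\hat v|\le\eps$ such that
\begin{gather}
\|u(1)-\hat v\|^2_{L^2(-1,1)}\le2\|u(0)-\bar v\|^2_{L^2(-2,2)},\label{E:step1}\\
\TV(\hat v;I)\le8N|I|+C\eps\quad\text{for all open intervals }I\subset(-1,1).\label{E:step2}
\end{gather}
\item[(b)] There is $\delta_1>0$, depending only on $f$ and $\Omega$, with the following property. If $\TV(u(0);(-2,2))\le\delta_1$, then $u(t)=\mathcal S_t\big(u(0)\mathbf 1_{(-2,2)}\big)$ on $I_t$ for all regular $t\in[0,1]$.
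\end{enumerate}
\end{theorem}

Both theorems can be applied at any place and scale, since translations and dilations of the $(t,x)$-plane preserve entropy solutions.

\begin{corollary}\label{C:BV}
Let $u$ be an entropy solution in an open set $U\subset\R^2$, with $|u|\le\eps\le\eps_0$. Then $u\in\BV_\loc(U)$, and locally $t\mapsto u(t)$ has a representative which is Lipschitz in $L^1$. If $[t-5r,t]\times[x-6r,x+6r]\subset U$, then
\begin{equation}\label{E:localBV}
\TV(u(t);I)\le8N\frac{|I|}{r}+C\eps\quad\text{for all open intervals }I\subset(x-r,x+r).
\end{equation}
\end{corollary}

\begin{proof}
\step{1) One scale.} For an open interval $I$ define
\[
X(t,I)=\inf\big\{\|u(t)-v\|^2_{L^2(I)}:\ |v|\le\eps,\ \TV(v;I)\le17N\big\}.
\]
Let $I$ have length $2r$, and divide the concentric double $2I$ into $2^{10}$ equal intervals $I'$. Gluing competitors on these intervals gives a function with variation at most $2^{10}(17N+2\eps)\le M$. Theorem \ref{T:step}(a), rescaled, turns it into a function with variation at most $16N+C\eps\le17N$ on $I$. Therefore
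\begin{equation}\label{E:iter}
X(t,I)\le2\sum_{I'\subset2I}X(t-r,I'),
\end{equation}
provided $t$ and $t-r$ are regular and $[t-r,t]\times\overline{3I}\subset U$.

\step{2) Iteration.} Suppose that $[t_0-2,t_0]\times[-3,3]\subset U$, and let $t$ range in a small interval $\mathcal T$ around $t_0$. Put $r_n=2^{-9n}$ and $\tau_n=\sum_{k<n}r_k$. Let $\mathcal G_n$ be the partition of $(-1-\tau_n,1+\tau_n)$ into intervals of length $2r_n$, and set
\[
X_n(t)=\sum_{I\in\mathcal G_n}X(t-\tau_n,I).
\]
Up to endpoints, the double of an interval of $\mathcal G_n$ is a union of intervals of $\mathcal G_{n+1}$. Each interval of $\mathcal G_{n+1}$ lies in at most two such doubles. Thus \eqref{E:iter} gives $X_n(t)\le4X_{n+1}(t)$ for a.e.\ $t\in\mathcal T$ and all $n$.

Taking the mean value of $u(t)$ as a competitor, we get
\[
X(t,I)\le\frac1{|I|}\iint_{I\times I}|u(t,x)-u(t,x')|^2\,dx\,dx' .
\]
Choose $\varphi$ equal to $1$ on the region involved. H\"older's inequality and \eqref{E:frac} give
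\[
\int_{\mathcal T}X_n\,dt\le\frac C{r_n}\,r_n^{3/4}\big(r_n^2F_\varphi(2r_n)\big)^{1/4}\le C_\varphi r_n^{1/4}.
\]
Hence $\int_{\mathcal T}X_0\,dt\le C_\varphi4^n2^{-9n/4}\to0$. By lower semicontinuity of the variation,
\begin{equation}\label{E:17}
\TV(u(t);(-1,1))\le17N\qquad\text{for a.e. }t\in\mathcal T .
\end{equation}

\step{3) Conclusion.} After rescaling, \eqref{E:17} applies near every point of $U$. By the equation, $u$ is then in $\BV_\loc$ and is locally Lipschitz in time with values in $L^1$. For this representative all times are regular, and \eqref{E:17} holds at all times. Under the hypothesis of \eqref{E:localBV} it gives $\TV(u(t-r);(x-2r,x+2r))\le17N$. Apply Theorem \ref{T:step}(a) with $\bar v=u(t-r)$. Then \eqref{E:step1} forces $\hat v=u(t)$, and \eqref{E:step2} is \eqref{E:localBV}.
\end{proof}

The next statement does not use (H3).

\begin{proposition}\label{P:weakL2}
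In the setting of Theorem \ref{T:BC}, for all $\Theta>0$,
\[
\Ll^2\big(\{|\nabla u|>\Theta\}\big)\le C\,\frac{\mathfrak m(\R^+)+\TV(\bar u)}{\Theta^2}.
\]
\end{proposition}

\begin{proof}
Since $\nabla_tu=-Df(u)\nabla_xu$, it suffices to estimate the sets $B_t=\{|\nabla_xu(t)|>\Theta\}$. For all $t$ we have $\Ll^1(B_t)\le C\,\TV(\bar u)/\Theta$. Let $\tau=2C/\Theta$, with $C$ the constant in \eqref{E:BC}. For $t>\tau$ that inequality yields $\Ll^1(B_t)\le2C\,\mathfrak m([t-\tau,t+\tau])/\Theta$. Integrate the first bound over $(0,\tau)$ and the second over $(\tau,\infty)$.
\end{proof}

Weak $L^2$ cannot be replaced by $L^2$. Indeed, a centered compression wave of Burgers' equation equals $x/t$ in a sector $|x|<-\eps t$.

\begin{corollary}\label{C:SBV}
In the setting of Corollary \ref{C:BV}, $u$ coincides near every point of $U$ with a trajectory of $\mathcal S$. It satisfies (2) and (3) of Theorem \ref{T:main} in $U$, and it satisfies \eqref{E:GL} if $U=(0,T)\times\R$.
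\end{corollary}

\begin{proof}
Fix $(t_0,x_0)\in U$. By \eqref{E:localBV}, the variation of $u(t_0-h/2)$ on $(x_0-2h,x_0+2h)$ is at most $C\eps$ when $h$ is small. Theorem \ref{T:step}(b), at scale $h$, shows that near $(t_0,x_0)$ the solution is a semigroup trajectory of small variation. Countably many such neighborhoods cover $U$, so Theorem \ref{T:BC} and Proposition \ref{P:weakL2} give (2) and (3).

For \eqref{E:GL} use \eqref{E:localBV} with $r=t/6$. If $b-a>2r$, cover $(a,b)$ by at most $(b-a)/r$ open intervals of length $2r$.
\end{proof}

\section{Fractional regularity, traces and characteristics}\label{S:frac}

In this section $u$ is an entropy solution in an open rectangle $R$, with $|u|\le\eps\le\eps_0$.

\subsection{Proof of Theorem \ref{T:frac}}

\step{1) The interaction identity.} Let $A,B,A',B'$ be bounded functions of $(t,y)$ with compact support. Suppose that
\[
A_t+B_y=\omega+k,\qquad A'_t+B'_y=\omega'+k',
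\]
where $\omega,\omega'$ are finite measures and $k,k'$ are bounded functions. Define
\[
\mathcal M_hA(y)=\int_y^{y+h}A-\int_{y-h}^yA,\qquad\Delta_hA=A(\cdot+h)+A(\cdot-h)-2A .
\]
The operator $\mathcal M_h$ is antisymmetric and $\partial_y\mathcal M_h=\Delta_h$. Mollify all the functions, integrate $\frac d{dt}\int A\,\mathcal M_hA'\,dy$ in time, and remove the mollification. This gives
\begin{equation}\label{E:inter}
\begin{aligned}
\iint(B\Delta_hA'-B'\Delta_hA)\le{}&2h\big(\|A\|_\infty|\omega'|(\R^2)+\|A'\|_\infty|\omega|(\R^2)\big)\\
&+\|k'\mathcal M_hA\|_{L^1}+\|k\mathcal M_hA'\|_{L^1}.
\end{aligned}
\end{equation}
Note that $h^{-1}\mathcal M_hA$ is bounded by $2\|A\|_\infty$ and tends to $0$ a.e.\ as $h\downarrow0$.

\step{2) Coercivity.} Fix $i$ and use the coordinates $(t,y)=(t,y_i)$. For $|\zeta|\le2\eps$ take
\[
A=\frac{\varphi\chi^+_{i,\zeta}(u)}{\rho_i(u)},\quad A'=\frac{\varphi\chi^-_{i,\zeta}(u)}{\rho_i(u)},\quad B=\tilde\Lambda_i(\zeta,u)A,\quad B'=\tilde\Lambda_i(\zeta,u)A'.
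\]
By \eqref{E:dom}, the masses of $\omega,\omega'$ are at most $C\int\varphi\,d\mu$, while $|k|+|k'|\le C|\nabla\varphi|$. Since $AA'=0$, the left side of \eqref{E:inter} equals
\[
\sum_\pm\iint A(y)A'(y\pm h)\big(\tilde\Lambda_i(\zeta,u(y))-\tilde\Lambda_i(\zeta,u(y\pm h))\big)\,dy\,dt .
\]
For two states $u,u'$, \eqref{E:tilde} gives
\[
\tilde\Lambda_i(\zeta,u)-\tilde\Lambda_i(\zeta,u')=\tfrac34(w_i-w_i')+\OO(\eps)|u-u'| .
\]
Moreover $\int\chi^+_{i,\zeta}(u)\chi^-_{i,\zeta}(u')\,d\zeta$ is comparable to $(w_i-w_i')_+^7$. Integrate \eqref{E:inter} in $\zeta$. With a superscript $h$ denoting translation in $y$, we obtain
\begin{equation}\label{E:coerc}
\iint\varphi\varphi^h\big(c|w_i-w_i^h|^8-C\eps|u-u^h|^8\big)\,dy\,dt\le h\,\mathcal R(h).
\end{equation}
Here $\mathcal R(h)\le C\|\nabla\varphi\|_{L^1}$, because $\int\varphi\,d\mu\le C\|\nabla\varphi\|_{L^1}$ by the definition of $\mu$. Also $\limsup_{h\downarrow0}\mathcal R(h)\le C\int\varphi\,d\mu$, by dominated convergence.

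\step{3) Summing over the families.} Integrate \eqref{E:coerc} over $0<h<2\delta$ and return to the variable $x$. We have
\[
\{|x-x'|<\delta\}\subset\{|y_i-y_i'|<2\delta\}\subset\{|x-x'|<4\delta\}.
\]
Summing over $i$, we thus find
\[
F_\varphi(\delta)\le C\sup_{h<2\delta}\mathcal R(h)+C\eps F_\varphi(4\delta).
\]
Take $C\eps\le\frac12$. Since $F_\varphi(\delta)\to0$ as $\delta\to\infty$, iteration gives the first bound in \eqref{E:frac}. The upper limit at $0$ is therefore finite, and the same inequality gives the second bound. \qed

\smallskip
Let $u_\delta$ be the convolution of $u$ in $x$ with a standard even mollifier $\varrho_\delta$. By the equation, $u_\delta$ is $C/\delta$-Lipschitz in $(t,x)$. By \eqref{E:frac}, locally $\|u-u_\delta\|_{L^8}\lesssim\delta^{1/8}$, uniformly in $u$. Hence \emph{the entropy solutions in $R$ with $|u|\le\eps_0$ form a precompact subset of $L^1_\loc(R)$.}

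\subsection{Traces}
An \emph{$i$-curve} is a Lipschitz curve $x=\gamma(t)$, $t_1\le t\le t_2$, contained in $R$ and such that $\dot\gamma=\bar\lambda_i+\OO(\eps)$. For $N=2$ the next lemma follows from the trace theorem of Talamini \cite{T2}. We give a proof for all $N$, by blow-up as in \cite{Vasseur,T2}.

\begin{lemma}\label{L:trace}
For every $i$-curve $\gamma$ there are measurable functions $u^\pm(t)$, with $|u^\pm|\le\eps$, such that for every $C^2$ entropy pair
\begin{equation}\label{E:trace}
\frac1\delta\int_0^\delta(q-\dot\gamma\eta)\big(u(t,\gamma(t)\pm z)\big)\,dz\ \overset*\rightharpoonup\ (q-\dot\gamma\eta)(u^\pm)\quad\text{in }L^\infty(t_1,t_2)
\end{equation}
as $\delta\downarrow0$. In particular the restriction of $\mu_\eta$ to the graph of $\gamma$ over $(t_1,t_2)$ is $([q]-\dot\gamma[\eta])\,dt$, where brackets denote the jump from $u^-$ to $u^+$.
\end{lemma}

\begin{proof}
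We treat the right side, in the coordinate $z=x-\gamma(t)$.

\step{1) Weak traces.} We have $\eta_t+(q-\dot\gamma\eta)_z=\mu_\eta$. So the integral of $q-\dot\gamma\eta$ against a test function of $t$ is $\BV$ in $z$. It follows that the left side of \eqref{E:trace} has a weak$^*$ limit $c_\eta(t)$, which is the boundary term in Green's formula on $\{z>0\}$. Along a sequence $\delta\downarrow0$, the distributions of the values of $u$ for $0<z<\delta$ converge to a Young measure $\pi_t$. Then
\[
c_\eta(t)=\langle\pi_t,q-\dot\gamma(t)\eta\rangle\quad\text{for a.e. }t,
\]
and it suffices to show that $\pi_t$ is a Dirac mass for a.e.\ $t$.

\step{2) Blow-up.} Consider the countably many entropies $\chi^\pm_{j,\zeta}$ with $\zeta$ rational, $|\zeta|\le2\eps$. Fix $t_0$ at which the last formula holds for all of them, which is a Lebesgue point of $\dot\gamma$ and of their traces $c_\eta$, and such that
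\[
\mu(\{|t-t_0|<r,\ 0<z<r\})=o(r).
\]
Almost every $t_0$ has the last property. Indeed the time marginals of the restrictions of $\mu$ to $\{0<z<r\}$ decrease to $0$ with $r$, and so do their Lebesgue densities.

By compactness, $u(t_0+rt,\gamma(t_0+rt)+rz)$ converges in $L^1_\loc$ to some $u_\infty$ along a sequence $r\downarrow0$. Put $s=\dot\gamma(t_0)$. For each of our entropies the field $W_\eta=(\eta,q-s\eta)(u_\infty)$ satisfies
\begin{equation}\label{E:green}
\iint_{z>0}W_\eta\cdot\nabla\phi+c_\eta(t_0)\int\phi(t,0)\,dt=0
\end{equation}
for all Lipschitz $\phi$ with compact support.

\step{3) Entropies with disjoint supports.} Let $\eta=\chi^+_{j,\zeta}$ and $\eta'=\chi^-_{j,\zeta'}$, with $\zeta'\le\zeta$. We claim that
\begin{equation}\label{E:disj}
c_\eta(t_0)\,c_{\eta'}(t_0)=0 .
\end{equation}
Suppose not. The field $W_\eta/c_\eta-W_{\eta'}/c_{\eta'}$, extended by zero to $z<0$, is divergence free by \eqref{E:green}. It is therefore $\nabla^\perp Y$ for a Lipschitz function $Y$ vanishing on $\{z\le0\}$.

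At each point one of $W_\eta$, $W_{\eta'}$ vanishes. Hence $W_\eta\cdot\nabla Y=0$ a.e. For the same reason $W_\eta=0$ a.e.\ on $\{Y=0\}$, since $\nabla Y=0$ a.e.\ there. Replace $\phi$ in \eqref{E:green} by $\phi\,e^{-nY^2}$. We get
\[
\iint_{z>0}e^{-nY^2}W_\eta\cdot\nabla\phi+c_\eta(t_0)\int\phi(t,0)\,dt=0 .
\]
The first integral tends to $0$ as $n\to\infty$. Thus $c_\eta(t_0)=0$, a contradiction.

\step{4) Reduction of $\pi_{t_0}$.} For $j\ne i$ the function $\Lambda_j-s$ has a fixed strict sign. Then \eqref{E:disj} says that $\pi_{t_0}$ cannot charge both $\{w_j>\zeta\}$ and $\{w_j<\zeta\}$. So $\pi_{t_0}$ is supported on a $w_i$-segment. Let $\{a\le w_i\le b\}$ be the smallest such segment, and suppose $a<b$.

Since $\lambda_i$ is strictly increasing along the segment, there are rationals $a<\zeta'<\zeta<b$ such that $\lambda_i-s$ has no zero for $w_i\in(a,\zeta')\cup(\zeta,b)$. By the averaging property in Lemma \ref{L:chi}, $\Lambda_i(\zeta,\cdot)-s$ has a fixed strict sign for $w_i\in(\zeta,b]$. The same holds for $\Lambda_i(\zeta',\cdot)-s$ and $w_i\in[a,\zeta')$. Both factors in \eqref{E:disj} are then nonzero, which is impossible. Hence $a=b$.
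\end{proof}

\subsection{Characteristics}
Our fronts will move along curves of the following two kinds.

\begin{lemma}\label{L:char}
Fix a point of $R$ and a family $i$. The following $i$-curves issue from that point, and can be continued as long as they stay in $R$.
\begin{enumerate}
\item[(a)] For each $\xi=\bar\lambda_i+\OO(\eps)$, the line of slope $\xi$ in the $(t,y_i)$-plane. It satisfies $\rho_i(u^\pm)\dot\gamma-m_i(u^\pm)=\xi$ a.e.
\item[(b)] A \emph{generalized $i$-characteristic}: for a.e.\ $t$ there is $\tau\le0$ such that $u^+=S_i(\tau,u^-)$ and $\dot\gamma=s_i(\tau,u^-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The line is an $i$-curve because $y_i-x$ has Lipschitz constant $\OO(\eps)$. For a.e.\ $(t,z)$,
\[
\partial_t\big(y_i(t,\gamma(t)+z)\big)=(\rho_i\dot\gamma-m_i)\big(u(t,\gamma(t)+z)\big).
\]
Average in $z$ and apply \eqref{E:trace} to the pair $(\rho_i,m_i)$.

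(b) Solve $\dot\gamma_\delta=\lambda_i(u_\delta(t,\gamma_\delta))$ from the given point. Along a sequence, $\gamma_\delta\to\gamma$ uniformly and $\dot\gamma_\delta\overset*\rightharpoonup\dot\gamma$, where $\gamma$ is an $i$-curve. At a.e.\ time where $u^+\ne u^-$, Lemma \ref{L:trace} gives the Rankine--Hugoniot condition and $[q_0]-\dot\gamma[\eta_0]\le0$. The assertion then holds with $\tau<0$, by \eqref{E:prod}. It remains to show that $\dot\gamma=\lambda_i(u^+)$ a.e.\ where $u^+=u^-$.

Write the restriction of $\mu$ to the graph of $\gamma$ as $k(t)\,dt$, so that $k=0$ where $u^+=u^-$. Fix a compact interval $\mathcal T\subset(t_1,t_2)$, a function $\phi\in C^1_c(\mathcal T;[0,1])$, and the pair $(\eta,q)=(\chi^+_{i,\zeta},\psi^+_{i,\zeta})$. Set
\[
\Phi_\delta(z)=\int\phi(t)\,(q-\dot\gamma_\delta\eta)\big(u(t,\gamma_\delta(t)+z)\big)\,dt .
\]
The variation of $\Phi_\delta$ on $(-r,r)$ is at most $C\mu(\{t\in\mathcal T,\ |x-\gamma_\delta(t)|\le r\})+C_\phi r$. Compare its mean over $(0,r)$ with its mean against $\varrho_\delta$. Let $\delta\downarrow0$, and then let $r\downarrow0$ using \eqref{E:trace}. This gives
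\begin{equation}\label{E:char1}
\int\phi\,(q-\dot\gamma\eta)(u^+)\,dt\le\limsup_{\delta\downarrow0}\int\varrho_\delta\Phi_\delta\,dz+C\int_{\mathcal T}k\,dt .
\end{equation}
By Lemma \ref{L:chi}, $q-\lambda_i\eta\le0$. Hence, for any $\varphi$ equal to $1$ near the graph of $\gamma$ over $\mathcal T$ and for small $\delta$,
\begin{align*}
\int\varrho_\delta\Phi_\delta\,dz&\le\frac C{\delta^2}\int_{\mathcal T}\iint_{|z|,|z'|<\delta}|u(t,\gamma_\delta+z)-u(t,\gamma_\delta+z')|\,dz\,dz'\,dt\\
&\le C|\mathcal T|^{7/8}F_\varphi(2\delta)^{1/8}.
\end{align*}
Use the second bound in \eqref{E:frac} and shrink the support of $\varphi$ to the graph. The upper limit in \eqref{E:char1} is then at most $C|\mathcal T|^{7/8}(\int_{\mathcal T}k)^{1/8}$. Let $\phi\uparrow1$ and shrink $\mathcal T$ to a Lebesgue point. We conclude that
\[
\chi^+_{i,\zeta}(u^+)\big(\Lambda_i(\zeta,u^+)-\dot\gamma\big)\le0\quad\text{a.e.\ on }\{k=0\}.
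\]
Letting $\zeta\uparrow w_i(u^+)$ through the rationals gives $\dot\gamma\ge\lambda_i(u^+)$. The same argument for the pair $-(\chi^-_{i,\zeta},\psi^-_{i,\zeta})$ gives the opposite inequality.
\end{proof}

\section{Front tracking steered by the solution}\label{S:ft}

From now on $u$ is as in Theorem \ref{T:step}. Fix $\nu\in(0,\eps)$ and a step function $\bar v$ vanishing outside $(-2,2)$, with $|\bar v|\le\eps$ and $\TV(\bar v)\le M+1$. We build a piecewise constant function $v=v^\nu$ on $[0,1]\times\R$ with $v(0)=\bar v$.

As in \cite{CKV}, $v$ need not be an approximate solution, because its fronts do not have the Rankine--Hugoniot speeds. To keep their number finite, we let them interact linearly in the coordinates $w$, and we correct the resulting defects at the times $k\nu$.

\begin{definition}
A \emph{configuration} is a finite ordered list of fronts $\alpha$ with positions $x_\alpha\le x_{\alpha+1}$. Each front has a family $i_\alpha$, a \emph{defect} $\kappa_\alpha\ge0$, and left and right states $v^\pm_\alpha$, with $v_\alpha^+=v^-_{\alpha+1}$. Its \emph{jump} is $J_\alpha=w(v^+_\alpha)-w(v^-_\alpha)$, and its \emph{strength} $\sigma_\alpha$ is the $i_\alpha$-th component of $J_\alpha$. We require
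\begin{equation}\label{E:front}
|J_\alpha-\sigma_\alpha e_{i_\alpha}-P_{i_\alpha}(\sigma_\alpha,v^-_\alpha)|\le\kappa_\alpha,\qquad\sigma_\alpha\le\nu+\kappa_\alpha .
\end{equation}
The front is a \emph{shock} if $\sigma_\alpha<0$ and a \emph{rarefaction} otherwise. We set $b_\alpha=|\sigma_\alpha|+\kappa_\alpha$ and $V=\sum_\alpha|\sigma_\alpha|$.
\end{definition}

The configuration evolves by three rules.

\step{Start and restarts.} At $t=0$ replace each jump of $\bar v$ by the $N$ waves of its Lax solution, with zero defects. Cut each rarefaction into fronts of strength $\nu$, followed by one front of strength at most $\nu$. At each time $k\nu<1$ do the same for the jump $(v^-_\alpha,v^+_\alpha)$ of every front.

\step{Motion.} An $i$-shock follows a generalized $i$-characteristic of $u$. An $i$-rarefaction $\alpha$ follows the line of slope $\tilde\lambda_i(v_\alpha^+)$ in the $(t,y_i)$-plane, where $y_i$ is the coordinate built from $u$. All speeds are smaller than $1$ in modulus, so the fronts stay in $[-3,3]$.

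\step{Collisions.} Call two consecutive fronts $\alpha$, $\beta=\alpha+1$ \emph{separating} if $i_\alpha<i_\beta$, or if both are $i$-rarefactions and $\tilde\lambda_i(v^+_\alpha)<\tilde\lambda_i(v^+_\beta)$. Suppose that they have the same position and are not separating.
\begin{itemize}
\item If $i_\alpha>i_\beta$, exchange them in the list. Each keeps its family, jump and defect.
\item If $i_\alpha=i_\beta$, merge them into one front, adding the jumps and the defects.
\end{itemize}
Then increase the defect of each outgoing front by $C_1\mathcal I$. Here $C_1$ is a constant and
\[
\mathcal I=\eps^2b_\alpha b_\beta+\begin{cases}|\sigma_\alpha\sigma_\beta|(|\sigma_\alpha|+|\sigma_\beta|)&\text{for a merger involving a shock,}\\0&\text{otherwise.}\end{cases}
\]
Repeat this, in any order, until all consecutive fronts with equal positions are separating.

\smallskip
Restarts, exchanges and mergers are called \emph{operations}. None of them changes $v(t,\cdot)$ as an element of $L^1$. Let $\mathcal K_k$ be the value of $\sum_\alpha\kappa_\alpha$ at the end of the $k$-th time step, before the restart.

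\begin{lemma}\label{L:ft}
For a suitable $C_1$, the construction reaches $t=1$ after finitely many operations, and the following holds.
\begin{enumerate}
\item[(a)] $|v_\alpha^\pm|+|\sigma_\alpha|\le C\eps$, and $V(t)\le C\,\TV(\bar v)+C\eps^2\le C$.
\item[(b)] $\sum_k\mathcal K_k\le C\eps^2$. Hence $\sum_\alpha\kappa_\alpha\le C\eps^2$ and $\int_0^1\sum_\alpha\kappa_\alpha\,dt\le C\nu$.
\item[(c)] The $k$-th restart changes the families, positions and strengths as follows: fronts of zero strength are inserted at existing positions, and then the strengths are altered by a total amount of at most $C\mathcal K_k$.
\item[(d)] Collisions do not increase $V$, and the sum of $|\Delta V|$ over all collisions is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_i(\alpha)$ be the sum of the strengths of the $i$-fronts $\beta\le\alpha$. We prove by induction on the operations that \eqref{E:front} holds together with
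\begin{equation}\label{E:boot}
|\omega_i(\alpha)|\le3\eps,\qquad V\le V(0)+1,\qquad\sum_\alpha\kappa_\alpha\le\eps .
\end{equation}
By \eqref{E:front},
\[
|w_i(v_\alpha^+)-\omega_i(\alpha)|\le\sum_\beta\big(C|\sigma_\beta|^3+\kappa_\beta\big).
\]
Since $V(0)\le C\,\TV(\bar v)$, \eqref{E:boot} implies $|\sigma_\alpha|\le6\eps$ and $|v_\alpha^\pm|\le C\eps$. At $t=0$ the sum just written is $\OO(\eps^2)$, and $\omega_i$ is monotone within each Riemann fan. So initially $|\omega_i|\le2\eps$.

\step{1) Collisions preserve \eqref{E:front}.} We have $|J_\beta|\le Cb_\beta$. Moving the left state of $\alpha$ by $\pm J_\beta$ changes $P_{i_\alpha}(\sigma_\alpha,\cdot)$ by at most $C|\sigma_\alpha|^3b_\beta\le C\eps^2b_\alpha b_\beta$. The same holds with $\alpha$ and $\beta$ interchanged. In a merger there is also the error
\[
P_i(\sigma_\alpha+\sigma_\beta,v_\alpha^-)-P_i(\sigma_\alpha,v_\alpha^-)-P_i(\sigma_\beta,v_\alpha^-).
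\]
It vanishes for two rarefactions. Otherwise it is at most $C|\sigma_\alpha\sigma_\beta|(|\sigma_\alpha|+|\sigma_\beta|)$, because $|\partial^2_\sigma P_i|\le C|\sigma|$. So the first condition in \eqref{E:front} is preserved if $C_1$ is large.

The second condition needs checking only when two rarefactions merge. They are not separating, so by \eqref{E:tilde}
\[
0\ge\tilde\lambda_i(v_\beta^+)-\tilde\lambda_i(v_\beta^-)\ge\sigma_\beta-C\eps b_\beta .
\]
Thus $\sigma_\beta\le\kappa_\beta$, and $\sigma_\alpha+\sigma_\beta\le\nu+\kappa_\alpha+\kappa_\beta$.

\step{2) Restarts.} By \eqref{E:front}, the $j$-th wave of the Riemann problem of an $i$-front $\alpha$ has strength $\delta_{ij}\sigma_\alpha+\OO(\kappa_\alpha)$. If the $i$-th wave has to be cut, then $\sigma_\alpha=\nu+\OO(\kappa_\alpha)$. In that case its first piece differs from $\sigma_\alpha$ by $\OO(\kappa_\alpha)$, and the other pieces add up to $\OO(\kappa_\alpha)$. This proves (c).

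\step{3) Total amount of interaction.} Consider
\[
Z=108\,\eps^2(V+Q)-\sum_\alpha(\sigma_\alpha)_-^3,\qquad Q=\sum_{\alpha<\beta,\ i_\alpha\ge i_\beta}b_\alpha b_\beta .
\]
Look first at a collision before the defects are increased. Then $V$ does not grow, and $Q$ drops by at least $b_\alpha b_\beta$. The cubic sum changes only in two cases.
\begin{itemize}
\item If two shocks merge, it grows by $3|\sigma_\alpha\sigma_\beta|(|\sigma_\alpha|+|\sigma_\beta|)$.
\item If a shock and a rarefaction merge, let $\varsigma=\min(|\sigma_\alpha|,|\sigma_\beta|)$. The cubic sum drops by at most $108\eps^2\varsigma$, while $V$ drops by $2\varsigma$. Also $|\sigma_\alpha\sigma_\beta|(|\sigma_\alpha|+|\sigma_\beta|)\le72\eps^2\varsigma$.
\end{itemize}
In all cases $\Delta Z\le-\mathcal I$. Increasing the defects adds at most $C\eps^2\mathcal I$ to $Z$. By (c), the $k$-th restart adds at most $C\eps^2\mathcal K_k$.

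Sum over the operations performed so far, the current one included. Defects are created only in collisions, so $\sum_k\mathcal K_k+\sum_\alpha\kappa_\alpha\le2C_1\sum\mathcal I$, the first sum being over past restarts. We also have $|Z|\le C\eps^2$, both initially and after the current operation. Therefore $\sum\mathcal I\le C\eps^2+C\eps^2\sum\mathcal I$, that is
\[
\sum\mathcal I\le C\eps^2 .
\]
Collisions increase neither $V$ nor $\max_\alpha|\omega_i(\alpha)|$, and the $k$-th restart increases them by at most $C\mathcal K_k$. Hence
\[
|\omega_i|\le2\eps+C\eps^2,\qquad V\le V(0)+C\eps^2,\qquad\sum_\alpha\kappa_\alpha\le C\eps^2 .
\]
This closes the induction and proves (a), (b) and (d).

\step{4) Finiteness.} The distance between separating fronts increases strictly, in the coordinate $x$ or in the coordinate $y_i$. So after the collisions at a given time are resolved, the positions are distinct for a positive time, and the next meeting causes a collision. Each collision lowers the sum of the number of fronts and the number of pairs $\alpha<\beta$ with $i_\alpha>i_\beta$. Thus there are finitely many collisions between two restarts.
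\end{proof}

\section{Main estimate}\label{S:est}

We now prove Theorem \ref{T:step}. Define the relative entropies and fluxes
\begin{align*}
\eta_j(u|v)&=\eta_j(u)-\eta_j(v)-D\eta_j(v)(u-v),\\
q_j(u|v)&=q_j(u)-q_j(v)-D\eta_j(v)(f(u)-f(v)),
\end{align*}
and set $G_j(u,v,s)=q_j(u|v)-s\,\eta_j(u|v)$. For states of size $\OO(\eps)$ and $d=u-v$,
\begin{equation}\label{E:quad}
\eta_j(u|v)=\tfrac12d_j^2+\OO(\eps)|d|^2,\qquad q_j(u|v)=\tfrac12\bar\lambda_jd_j^2+\OO(\eps)|d|^2 .
\end{equation}

\subsection{Weights and dissipation at the fronts}
The amount of waves approaching a $j$-wave located at $x$ is
\[
A_j(t,x)=\sum_{x_\alpha<x,\ i_\alpha>j}|\sigma_\alpha|+\sum_{x_\alpha>x,\ i_\alpha<j}|\sigma_\alpha| .
\]
Let $K$ be a large constant. Put $\Gamma_{ij}=c_{ij}/(\bar\lambda_j-\bar\lambda_i)$ for $j\ne i$, and $\Gamma_{ii}=0$. Our weights are
\[
\hat a_j=1+K\eps A_j,\qquad a_j=\hat a_j+\sum_i\Gamma_{ij}\,\hat a_i\,w_i(v).
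\]
The last sum will cancel the terms $c_{ij}$ of \eqref{E:taylor}. It is of size $\OO(\eps)$ although the variation of $v$ is large. Only errors with a factor $\eps$ are then left for the terms $K\eps A_j$ to absorb.

Across an $i$-front with strength $\sigma$ and defect $\kappa$, the function $A_j$ jumps by $\sgn(i-j)|\sigma|$. Using \eqref{E:front} and $\hat a_i=a_i+\OO(\eps)$, we find
\begin{equation}\label{E:jumpa}
a_j^+-a_j^-=\Gamma_{ij}a_i^+\sigma-K\eps\sgn(j-i)|\sigma|+\OO(\eps|\sigma|+\kappa).
\end{equation}
As long as $K\eps(1+V)\le\frac12$, the implied constant does not depend on $K$, and $a_j\in[\frac12,2]$.

For a front $\alpha$, let $u^\pm$ be the traces of $u$ along it. Set $s_\alpha=s_{i_\alpha}(\sigma_\alpha,v_\alpha^-)$ and
\[
D_\alpha=\sum_j\big(a_j^+G_j(u^+,v_\alpha^+,\dot x_\alpha)-a_j^-G_j(u^-,v_\alpha^-,\dot x_\alpha)\big).
\]

\begin{lemma}\label{L:diss}
If $K$ is large and then $\eps_0$ is small, for a.e.\ $t$ every front satisfies
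\[
D_\alpha\le-c\,\eps|\sigma_\alpha|\,|\dot x_\alpha-s_\alpha|^2+C(\nu|\sigma_\alpha|+\kappa_\alpha).
\]
\end{lemma}

\begin{proof}
Drop the index $\alpha$, and put $s=\dot x=\bar\lambda_i+\OO(\eps)$, $v=v^-$ and $d=u^--v$. Split $D=D'+D''$, where
\begin{align*}
D'&=\sum_ja_j^+\big(G_j(u^+,v^+,s)-G_j(u^-,v,s)\big),\\
D''&=\sum_j(a_j^+-a_j^-)\,G_j(u^-,v,s).
\end{align*}
By \eqref{E:quad} and \eqref{E:jumpa},
\begin{equation}\label{E:D2}
D''\le\tfrac12a_i^+\sigma\sum_{j\ne i}c_{ij}d_j^2-cK\eps|\sigma|\sum_{j\ne i}d_j^2+C\eps|\sigma||d|^2+C\kappa .
\end{equation}
In $D'$ we may replace $v^+$ by $\Psi_i(\sigma,v)$, at a cost $C\kappa$.

\step{1) Shocks.} By Lemma \ref{L:char}(b), $u^+=S_i(\tau,u^-)$ and $s=s_i(\tau,u^-)$ with $\tau\le0$. Put $\theta=\tau-\sigma$, so that $\theta\le|\sigma|$. We need to expand
\[
H_j(v,\sigma,d,\theta)=G_j\big(S_i(\sigma+\theta,v+d),S_i(\sigma,v),s\big)-G_j(v+d,v,s),
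\]
where $s=s_i(\sigma+\theta,v+d)$. This is a smooth function near the origin, for all signs of $\sigma$ and $\theta$.

Since $G_j(u,v,s)=\OO(|u-v|^2)$, the function $H_j$ and its first derivatives in $(d,\theta)$ vanish on $\{(d,\theta)=0\}$. For $\sigma=0$ the Rankine--Hugoniot condition gives $H_j=\Pi_j(\theta,v+d)$. By Taylor's formula,
\begin{equation}\label{E:H}
H_j=\Pi_j(\theta,v+d)+\sigma B_j(d,\theta)+\OO(\eps)|\sigma|(|d|^2+\theta^2),
\end{equation}
where $B_j$ is the quadratic part of $\partial_\sigma H_j(0,0,d,\theta)$.

To compute $B_j$, take $v=0$. Then $f(u^+)-su^+=f(d)-sd$ and $D\eta_j(S_i(\sigma,0))=\delta_{ij}\sigma e_i+\OO(\sigma^2)$. Therefore
\[
H_j(0,\sigma,d,\theta)=\Pi_j(\sigma+\theta,d)-\delta_{ij}\sigma\big(f_i(d)-s_i(\theta,d)d_i\big)+\OO(\sigma^2).
\]
Inserting \eqref{E:taylor}, \eqref{E:hug} and \eqref{E:prod}, we get
\[
B_j=\delta_{ij}\Big(\tfrac14\theta^2+\tfrac12d_i^2+\tfrac12\theta d_i-\tfrac12\sum_{k\ne i}c_{ik}d_k^2\Big).
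\]
By \eqref{E:prod} and $\theta\le|\sigma|$,
\[
\sum_ja_j^+\Pi_j(\theta,v+d)=\frac{\theta^3}{12}\big(a_i^++\OO(\eps)\big)\le\frac{|\sigma|\theta^2}{12}\big(a_i^++C\eps\big).
\]
Now add \eqref{E:D2}, recalling that $\sigma=-|\sigma|$. The terms with $c_{ij}$ cancel, and
\[
D\le-a_i^+|\sigma|\Big(\tfrac12\big(d_i+\tfrac\theta2\big)^2+\tfrac1{24}\theta^2\Big)-cK\eps|\sigma|\sum_{j\ne i}d_j^2+C\eps|\sigma|(|d|^2+\theta^2)+C\kappa .
\]
For $K$ large and $\eps$ small this is at most $-\eps|\sigma|(|d|^2+\theta^2)+C\kappa$. Since $|s-s_i(\sigma,v)|\le C(|d|+|\theta|)$, the claim follows.

\step{2) Rarefactions.} The entropy $\sum_ja_j^+\eta_j(\cdot|v^+)$ is convex. By Lemma \ref{L:trace} and \eqref{E:ent}, $D'$ does not decrease if we replace $u^+$ by $u^-$. Differentiating $G_j$ in its second argument gives
\[
G_j(u^-,v^+,s)-G_j(u^-,v,s)=-\sigma\,n_j\cdot\big(f(u^-)-f(v)-sd\big)+\OO(\sigma^2+\kappa),
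\]
where $n_j=D^2\eta_j(v)r_i(v)=\delta_{ij}e_i+\OO(\eps)$.

By Lemma \ref{L:char}(a), $\rho_i(u^-)s-m_i(u^-)=\tilde\lambda_i(v)+\OO(\sigma+\kappa)$. This can be rewritten as
\[
\rho_i(u^-)\big(s-\lambda_i(v)\big)=m_i(u^-)-m_i(v)-\lambda_i(v)\big(\rho_i(u^-)-\rho_i(v)\big)+\OO(\sigma+\kappa).
\]
Hence
\begin{equation}\label{E:speed}
s=\lambda_i(v)+\ell_i(d)+\OO(\eps|d|+\sigma+\kappa).
\end{equation}
The matrix $D^2\eta_j\,Df$ is symmetric, so $n_j\cdot(Df(v)-\lambda_i(v))d=0$. With \eqref{E:taylor} and \eqref{E:speed} this yields
\begin{align*}
n_j\cdot\big(f(u^-)-f(v)-sd\big)&=n_j\cdot\big(f(u^-)-f(v)-Df(v)d-(s-\lambda_i(v))d\big)\\
&=\delta_{ij}\Big(\tfrac12d_i^2+\tfrac12\sum_{k\ne i}c_{ik}d_k^2\Big)+\OO(\eps|d|^2+\sigma+\kappa).
\end{align*}
The mixed term $d_i\ell_i(d)$ has disappeared; this is the reason for moving rarefactions in the coordinate $y_i$. Adding \eqref{E:D2}, we obtain
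\begin{align*}
D&\le-\tfrac12a_i^+\sigma d_i^2-cK\eps\sigma\sum_{j\ne i}d_j^2+C\eps\sigma|d|^2+C(\sigma^2+\kappa)\\
&\le-\eps\sigma|d|^2+C(\sigma^2+\kappa).
\end{align*}
Finally $|s-s_i(\sigma,v)|\le C(|d|+\sigma+\kappa)$ by \eqref{E:speed}, and $\sigma^2\le\nu\sigma+\kappa$ by \eqref{E:front}.
\end{proof}

We fix $K$ large enough for this lemma and for \eqref{E:transv} below. The constants may now depend on $K$.

\subsection{Balance of the relative entropy}

\begin{lemma}\label{L:balance}
For every regular $\tau\in(0,1]$,
\[
\|u(\tau)-v(\tau)\|^2_{L^2(I_\tau)}+c\,\eps\int_0^\tau\sum_{x_\alpha\in I_t}|\sigma_\alpha||\dot x_\alpha-s_\alpha|^2\,dt\le2\|u(0)-\bar v\|^2_{L^2(I_0)}+C\nu .
\]
\end{lemma}

\begin{proof}
Write $\eta^a(u|v)=\sum_ja_j\eta_j(u|v)$, and similarly $q^a(u|v)$. Since $a_j=1+\OO(\eps)$ and $|\bar\lambda_j|\le\frac12$, \eqref{E:quad} gives
\begin{equation}\label{E:equiv}
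\eta^a(u|v)=\big(\tfrac12+\OO(\eps)\big)|u-v|^2,\qquad|q^a(u|v)|\le\eta^a(u|v).
\end{equation}
Let $E(t)=\int_{I_t}\eta^a(u|v)\,dx$.

\step{1) Between operations.} Between two consecutive fronts $a$ and $v$ are constant, so $\eta^a(\cdot|v)$ is a convex entropy there. By \eqref{E:ent} and Lemma \ref{L:trace},
\[
\partial_t\eta^a(u|v)+\partial_xq^a(u|v)\le\sum_\alpha D_\alpha(t)\,\delta_{x_\alpha(t)} .
\]
By \eqref{E:equiv}, the flux through the ends of $I_t$ has the favorable sign. Hence $E'\le\sum_{x_\alpha\in I_t}D_\alpha$ in the sense of distributions.

\step{2) At a time $\bar t$ of operations.} Freeze the step functions $a$ and $v$ at their values at $\bar t-$. Apply \eqref{E:ent} on each of their intervals of constancy. It shows that $\int_{I_{\bar t}}\eta^a(u(t)|v)\,dx$ is a.e.\ equal to the sum of a nonincreasing function and a Lipschitz function of $t$. So $E$ can jump upward at $\bar t$ only through the change of the weights.

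The functions $A_j$ change by at most $|\Delta V|$ in a collision, and by at most $C\mathcal K_k$ in a restart. Accordingly $E$ is multiplied by at most $1+C\eps|\Delta V|$ or $1+C\eps\mathcal K_k$. By Lemma \ref{L:ft}, the product of all these factors is at most $1+C\eps$.

\step{3) Conclusion.} Integrate from $0$ to $\tau$, using Lemmas \ref{L:diss} and \ref{L:ft} and the regularity of the two times. We get
\[
E(\tau)+c\,\eps\int_0^\tau\sum_{x_\alpha\in I_t}|\sigma_\alpha||\dot x_\alpha-s_\alpha|^2\,dt\le(1+C\eps)E(0)+C\nu .
\]
The claim follows from \eqref{E:equiv}.
\end{proof}

\subsection{The decay estimate}
The positive waves of $v$ spread, even though its shocks move with the wrong speeds. As in the classical proof \cite[Ch.~10]{Bressan}, a weight accounts for the waves of the other families.

\begin{lemma}\label{L:decay}
Let $(x_k',x_k'')$, $k=1,\dots,n$, be disjoint intervals whose endpoints are not on fronts at $t=1$. For each $i$,
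\[
\sum_{k=1}^n\big(w_i(v(1,x_k''))-w_i(v(1,x_k'))\big)\le2\sum_{k=1}^n(x_k''-x_k')+n\nu+C\eps .
\]
\end{lemma}

\begin{proof}
Fix $i$ and work in the coordinate $y=y_i$. The position $z_\alpha(t)=y_i(t,x_\alpha(t))$ of a front satisfies $\dot z_\alpha=\bar\lambda_{i_\alpha}+\OO(\eps)$. Let $p=1-K\eps A_i\in[\frac12,1]$. A \emph{block} is the set of all fronts between two $i$-fronts $\alpha\le\beta$, ends included. Its weighted length is
\[
L_{\alpha\beta}(t)=\int_{z_\alpha}^{z_\beta}p\,dy .
\]

\step{1) Growth of a block.} Suppose that $\alpha$ and $\beta$ are rarefactions. Then $\dot z_\alpha=\tilde\lambda_i(v_\alpha^+)$ and $\dot z_\beta=\tilde\lambda_i(v_\beta^+)$. Between operations we therefore have
\[
\dot L_{\alpha\beta}=p_\beta^+\dot z_\beta-p_\alpha^+\dot z_\alpha-\sum_{\alpha<\gamma\le\beta}[p]_\gamma\dot z_\gamma=\sum_{\alpha<\gamma\le\beta}\big[p\,(\tilde\lambda_i(v)-\dot z_\gamma)\big]_\gamma ,
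\]
where $[\cdot]_\gamma$ is the jump across the front $\gamma$.

If $i_\gamma=j\ne i$, then $[p]_\gamma=-K\eps\sgn(j-i)|\sigma_\gamma|$. Also $[\tilde\lambda_i]_\gamma=\OO(\eps|\sigma_\gamma|+\kappa_\gamma)$, by \eqref{E:tilde} and \eqref{E:front}. The corresponding term is at least
\begin{equation}\label{E:transv}
cK\eps|\sigma_\gamma|-C\eps|\sigma_\gamma|-C\kappa_\gamma\ge-C\kappa_\gamma ,
\end{equation}
since these $c$ and $C$ do not depend on $K$. If $i_\gamma=i$, then $[p]_\gamma=0$, and the term equals $p\,(\sigma_\gamma+\OO(\eps)b_\gamma)$. This is at least $\hat\sigma_\gamma-C\kappa_\gamma$, where
\[
\hat\sigma_\gamma=\sigma_\gamma-C_2\eps|\sigma_\gamma|
\]
for a suitable constant $C_2$.

Let $\Sigma_{\alpha\beta}$ be the sum of $\hat\sigma_\gamma$ over the $i$-fronts of the block. Since $\hat\sigma_\alpha\le\nu+\kappa_\alpha$, we obtain
\begin{equation}\label{E:grow}
\dot L_{\alpha\beta}\ge\Sigma_{\alpha\beta}-\nu-C\sum_{\alpha\le\gamma\le\beta}\kappa_\gamma .
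\end{equation}

\step{2) An almost decreasing functional.} Define
\[
\mathcal P(t)=\max\sum\big(t(\Sigma_{\alpha\beta}-\nu)-L_{\alpha\beta}\big).
\]
The maximum is over all families of disjoint blocks, the empty family included, and the sum is over the blocks of the family. Thus $\mathcal P(0)=0$.

For $t>0$ the blocks of an optimal family begin and end with rarefactions. Otherwise one could increase the sum by shortening a block so as to drop a shock at its end, or by deleting a block made of one shock. Between operations $\mathcal P$ is the maximum of finitely many Lipschitz functions. At a.e.\ time its derivative is that of an optimal sum, so \eqref{E:grow} gives $\dot{\mathcal P}\le C\sum_\gamma\kappa_\gamma$.

The operations act on $\mathcal P$ as follows.
\begin{itemize}
\item An exchange alters neither the list of $i$-fronts nor $p$. It leaves $\mathcal P$ unchanged.
\item A merger in another family does not decrease $p$. It does not increase $\mathcal P$.
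\item After a merger of two $i$-fronts, each family of blocks comes from an earlier family with the same lengths. So $\mathcal P$ grows by at most $C_2\eps|\Delta V|$.
\item For a restart use Lemma \ref{L:ft}(c). Inserting fronts of zero strength does not increase $\mathcal P$, because they can be dropped from the ends of a block. Altering the strengths changes the sum of the $\Sigma_{\alpha\beta}$, and the function $p$, by at most $C\mathcal K_k$. All fronts lie in a bounded interval, so $\mathcal P$ grows by at most $C\mathcal K_k$.
\end{itemize}
By Lemma \ref{L:ft} and $\nu<\eps$, we conclude that $\mathcal P(1)\le C\eps$.

\step{3) Conclusion.} The left side of the claimed inequality is the sum of the $i$-th components of the jumps $J_\gamma$ located in the $n$ intervals. The fronts of the other families contribute at most $\sum_\gamma(C|\sigma_\gamma|^3+\kappa_\gamma)\le C\eps^2$. For the $i$-fronts, replacing $\sigma_\gamma$ by $\hat\sigma_\gamma$ costs at most $C\eps$. The $i$-fronts in $(x_k',x_k'')$, if there are any, span a block of weighted length at most $2(x_k''-x_k')$. The bound on $\mathcal P(1)$ now gives the claim.
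\end{proof}

\begin{proof}[Proof of Theorem \ref{T:step}]
(a) Extend $\bar v$ by zero. Approximate it in $L^2$ by step functions $\bar v^\nu$ supported in $[-2,2]$, with $|\bar v^\nu|\le\eps$ and variation at most $\TV(\bar v;(-2,2))+2\eps$. Let $v^\nu$ be the corresponding functions of Section \ref{S:ft}.

By Lemma \ref{L:ft} and Helly's theorem, $v^\nu(1)$ converges pointwise along a sequence $\nu\downarrow0$. The limit $\hat v$ satisfies $|\hat v|\le C\eps$, and Lemma \ref{L:balance} gives \eqref{E:step1}.

Let $\nu\downarrow0$ in Lemma \ref{L:decay}, with the intervals fixed and their endpoints outside a countable set. We find that the positive variation of $w_i(\hat v)$ on an interval $I$ is at most $2|I|+C\eps$. Its total variation is then at most $4|I|+C\eps$. The map $w\mapsto u$ is $2$-Lipschitz near $0$, so summing over $i$ gives \eqref{E:step2}.

Finally compose $\hat v$ with the projection onto the ball $\{|v|\le\eps\}$. This increases neither its variation nor its distance from $u(1)$.

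(b) Perform the same construction with $\bar v=u(0)\mathbf 1_{(-2,2)}$. By Lemma \ref{L:ft}, $\TV(v^\nu(t))\le C(\delta_1+\eps)$. So $v^\nu$ is a Lipschitz curve in $\mathcal D$ if $\delta_1$ and $\eps_0$ are small.

By \eqref{E:front}, the Lax solution of the Riemann problem at a front $\alpha$ differs at time $h$ from the single jump with speed $s_\alpha$ by at most $Ch((\sigma_\alpha)_+^2+\kappa_\alpha)$ in $L^1$. Hence for a.e.\ $t$ the integrand in \eqref{E:error} is at most
\[
C\sum_{x_\alpha\in I_t}\big(|\sigma_\alpha||\dot x_\alpha-s_\alpha|+\nu|\sigma_\alpha|+\kappa_\alpha\big).
\]
The right side in Lemma \ref{L:balance} now tends to $0$ with $\nu$. By the Cauchy--Schwarz inequality and Lemma \ref{L:ft}, so does the time integral of this sum. Thus, for regular $\tau$, the functions $v^\nu(\tau)$ converge in $L^1(I_\tau)$ both to $\mathcal S_\tau\bar v$, by \eqref{E:error}, and to $u(\tau)$, by Lemma \ref{L:balance}.
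\end{proof}

\appendix
\section{Table of notations}

\begin{center}
\begin{tabular}{ll}
$w_i$, $\bar\lambda_i$, $\ell_i$, $c_{ij}$ & Riemann invariants; coefficients in \eqref{E:taylor}\\
$S_i$, $s_i$, $\Psi_i$, $P_i$ & Hugoniot curve and speed; Lax curve and its cubic part\\
$\mathcal S_t$, $I_t$ & the semigroup; the interval $(-2+t,2-t)$\\
$\eta_j$, $\Pi_j$, $\mu$ & quadratic entropies; their production at a jump; dissipation\\
$\chi^\pm_{i,\zeta}$, $\Lambda_i$ & one-sided entropies and their speed, Lemma \ref{L:chi}\\
$y_i$, $\tilde\lambda_i$, $\tilde\Lambda_i$ & Lagrangian coordinate; speeds in that coordinate\\
$J_\alpha$, $\sigma_\alpha$, $\kappa_\alpha$ & jump, strength and defect of a front\\
$V$, $\mathcal K_k$ & total strength; total defect before the $k$-th restart\\
$A_j$, $a_j$, $D_\alpha$ & approaching waves; weights; entropy balance at a front
\end{tabular}
\end{center}

\end{document}
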